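# Sharp $L^p$ bounds for maximal functions along curves over local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbb K$ be a local field of characteristic zero and let $n\ge2$. We find the exact $L^p$ range of the maximal function over $\mathbb K$-dilates of any analytic curve of finite type in $\mathbb K^n$. For non-degenerate curves the range is $p>n$, and this persists in characteristic greater than $n$. Over $\mathbb C$ the result is a two-parameter maximal theorem for surfaces in $\mathbb R^{2n}$. The main step is a smoothing estimate weighted by a negative power of a positive average. Its proof does not use any decoupling theorem.

## 1. Introduction

### 1.1. Main results

Let $\mathbb K$ be $\mathbb R$, $\mathbb C$ or a non-archimedean local field, with its usual absolute value. Put $d=2$ if $\mathbb K=\mathbb C$ and $d=1$ otherwise, so that a disc of radius $r$ has Haar measure $\sim r^d$. Let $Q\subset\mathbb K$ be a closed disc. Let $\gamma$ be a map into $\mathbb K^n$, $n\ge2$, which is analytic near $Q$, that is, locally given by convergent power series. We study
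$$M_\gamma f(x):=\sup_{t\in\mathbb K\setminus\{0\}}\Big|\int_Q f(x-t\gamma(s))\,ds\Big|.$$
Write $\gamma^{[j]}(s)$ for the $j$th Taylor coefficient of $\gamma$ at $s$. The curve is *non-degenerate* if $\det(\gamma^{[1]},\dots,\gamma^{[n]})$ has no zero on $Q$.

**Theorem 1.1.** *Suppose the characteristic of $\mathbb K$ is zero or greater than $n$, and $\gamma$ is non-degenerate. Then $M_\gamma$ is bounded on $L^p(\mathbb K^n)$ if and only if $p>n$.*

For example, the maximal function over all dilates and all rotations $z\mapsto e^{i\vartheta}z$ of the surface $\{(s,s^2,\dots,s^n):s\in\mathbb C,\ |s|\le1\}$ is bounded on $L^p(\mathbb R^{2n})$ exactly when $p>n$. The condition on the characteristic cannot be weakened (§8).

In characteristic zero we can allow degenerate points. Say that $\gamma$ has *finite type* if it maps no open set into an affine hyperplane. Let $m(\gamma)$ be the largest order of vanishing, at a point of $Q$, of a function $\xi\cdot\gamma(s)-c$ with $c\ne0$. This is the highest order of contact of the curve with a hyperplane that misses the origin.

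**Theorem 1.2.** *Suppose $\mathbb K$ has characteristic zero and $\gamma$ has finite type. Then $n\le m(\gamma)<\infty$, and $M_\gamma$ is bounded on $L^p(\mathbb K^n)$ if and only if $p>m(\gamma)$.*

Both results come from one weighted inequality. Fix $C_0\geq1$. A *model curve* is a power series $\gamma(s)=\sum_{j\ge0}v_js^j$ with
$$|v_j|\le C_04^{-j}\quad(j\ge1),\qquad |\det(\gamma^{[1]}(s),\dots,\gamma^{[n]}(s))|\ge C_0^{-1}\quad(|s|\le1).$$
The vector $v_0$ is unrestricted, and we set $R:=1+|v_0|$. Fix a test function $0\le\chi\le1$ supported in $|s|\le1$ and equal to $1$ for $|s|\le1/2$. Define
$$A_tf(x):=\int f(x-t\gamma(s))\chi(s)\,ds .$$
Let $\varpi=1/2$ in the archimedean case, and let $\varpi$ be a uniformiser otherwise. Put $q:=|\varpi|^{-1}$, $\mathbb T:=\{q^{-1}\le|t|\le1\}$ and $L:=nd+1$.

**Theorem 1.3.** *Suppose the characteristic of $\mathbb K$ is zero or greater than $n$, and $\gamma$ is a model curve. Let $n<p\le n+1$, $0<\sigma<d(p-n)/(4n)$ and $\varepsilon>0$. If $f\in L^1\cap L^\infty$ has Fourier support in $\{\lambda/q\le|\xi|\le q\lambda\}$, where $\lambda\ge1$, then there is a function $g\ge0$ with*
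$$\|g\|_1\lesssim\lambda^\varepsilon\|f\|_2^2,\qquad \|g\|_\infty\lesssim\|f\|_\infty^2,\qquad g(x+w)\lesssim(1+\lambda|w|)^Lg(x),\tag{1.1}$$
*such that*
$$\int_{\mathbb K^n}\sup_{t\in\mathbb T}\frac{|A_tf(x)|^{2p-2}}{(A_tg(x))^{p-2}}\,dx\lesssim R^d\lambda^{-\sigma}\|f\|_2^2.\tag{1.2}$$

### 1.2. Comparison with previous results

For $\mathbb K=\mathbb R$, Theorem 1.1 is known, even for smooth curves. It is due to Bourgain [4] for $n=2$, to Beltran, Guo, Hickman and Seeger [1] and Ko, Lee and Oh [12] for $n=3$, to Gan, Maldague and Oh [5] for $n=4$, and to Gan, Oh and Shin [6] for $n\ge5$. The rescaling that leads from it to Theorem 1.2 is standard, see [10, 12]. The new contributions here are the theorems over the other fields and the inequality (1.2).

For $n\ge5$, unweighted local smoothing cannot reach the exponent $n$ [2]. The closest earlier work, [6], overcomes this by combining refined decoupling, wave envelope estimates for real cones and a weighted Kakeya-type inequality. We share with [6] the idea of playing refined decoupling, which originates in [8], against a bound for a positive operator. The only orthogonality we need, however, is the elementary $L^{2j}$ inequality for the moment curve in $\mathbb K^j$ [3, 7, 9]. We obtain the positive bound by absorption.

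Our frequency decomposition is a variant of those in [13] and [5]. Freezing the dominant Taylor coefficient, so that a cone becomes a cylinder, is a device of Pramanik and Seeger [14].

Theorem 1.2 is the case of curves of the hyperplane criterion of Iosevich and Sawyer [11]. The larger goal is the conjecture of Stein, Iosevich and Sawyer that Fourier decay of order $\rho\le1/2$ for a smooth hypersurface gives maximal bounds for $p>1/\rho$. **This paper does not settle that conjecture.** Our argument needs the frequency boxes in each class to be determined by a point of the manifold, and we know this only for curves.

### 1.3. Overview of the argument

Fix a frequency $\xi$ and a point $s$. As the scale $r$ decreases from $1$, the dominant Taylor term of $\xi\cdot\gamma$ at $s$ has degree $n$, then $n-1$, and so on. The transitions occur at scales $r_n\ge\dots\ge r_1$, whose product is about $|\xi|^{-1}$.

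Let $F_I$ be the part of the average coming from a cell $I\subset\mathbb K$ of size $r$, and let $G_I$ be a corresponding average of a majorant of $|f|^2$. We follow the quantity $\sum_I\int|F_I|^{2j}G_I^{1-j}$. While the term of degree $j$ dominates, the cells can be subdivided at almost no cost. At scale $r_j$ we lower $j$ by one, using $|F_I|^2\lesssim r_j^dG_I$. The total gain $|\xi|^{-d}$ pays for the supremum in $t$. A further gain comes from the fact that each frequency involves only a small set of $s$.

**Outline of the paper.** In §§2–3 we deduce the maximal bounds from Theorem 1.3. In §4 we decompose the frequency space and state two auxiliary results. Theorem 1.3 is proved in §5, and the auxiliary results in §§6–7. The necessary conditions are in §8.

**Notational conventions.** The Fourier transform uses the character $e(z)=\exp(2\pi i\operatorname{Re}z)$ in the archimedean case. Otherwise $e$ is trivial on the unit disc and on no larger disc. Test functions are compactly supported and smooth, or compactly supported and locally constant.

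A *bump at scale $B$* is a function on $\mathbb K$ supported in $|z|\lesssim B$. In the archimedean case its derivatives of order $k\geq0$ are $O_k(B^{-k})$. Otherwise it is $O(1)$ and constant on discs of some radius $\gtrsim B$.

For $r$ a power of $q$, the *cells of size $r$* are the dyadic intervals, the dyadic squares or the discs of that size, according to the field. Put $\omega(x):=(1+|x|)^{-L}$. Implied constants may depend on $\mathbb K,n,C_0,\chi$ and the exponents, but not on $R$ or $\lambda$. We read $0/0$ as $0$.

## 2. Weighted smoothing vs maximal bounds

**Proposition 2.1.** *Theorem 1.3 implies that every model curve satisfies*
$$\big\|\sup_{t\ne0}|A_tf|\big\|_p\lesssim R^{d/p}\|f\|_p\qquad(n<p\le\infty).$$

*Proof.* Let $\beta$ be a test function equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge q$. Let $P_{\le k}$ have multiplier $\beta(\varpi^k\xi)$. Put $P_k:=P_{\le k}-P_{\le k-1}$ and $\mathcal Mf:=\sup_{t\in\mathbb T}|A_tf|$.

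*Low frequencies.* The unit ball of the norm $|x|_R:=\inf_t(|t|+|x-tv_0|)$ has measure $O(R^d)$. Hence
$$\Omega(x):=\sup_{|t|\le1}\omega(x-tv_0)\lesssim(1+|x|_R)^{-L},\qquad\|\Omega\|_1\lesssim R^d.\tag{2.1}$$
With $\omega_l:=q^{lnd}\omega(\varpi^{-l}\,\cdot)$, define
$$\mathcal Hf(x):=\sup_{l\in\mathbb Z}\sup_{|t|\le1}|f|*\omega_l(x-\varpi^ltv_0).$$
By (2.1), $\mathcal H$ is at most $CR^d$ times the Hardy–Littlewood operator for $|\cdot|_R$, so it has weak $(1,1)$ constant $O(R^d)$. Its $L^\infty$ norm is $O(1)$. Thus $\|\mathcal H\|_{p\to p}\lesssim R^{d/p}$ for $p>1$.

*Absorption.* Fix $n<p\le n+1$. Write $\Delta_0:=P_{\le0}$ and $\Delta_k:=P_k$ for $k\ge1$. Let $\mathfrak m_k$ be the best constant in
$$\|\mathcal M\Delta_kf\|_p\le\mathfrak m_kR^{d/p}\|f\|_1^{1/p}\|f\|_\infty^{1-1/p},$$
and put $S_k:=\mathfrak m_0+\dots+\mathfrak m_k$. Since $\mathcal M\Delta_kf\le C_k\mathcal Hf$, each $\mathfrak m_k$ is finite and $\mathfrak m_0\lesssim1$.

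Let $k\ge1$, $\lambda=q^k$ and $\|f\|_\infty=1$. Apply Theorem 1.3 to $P_kf$. As $\|P_kf\|_2^2\lesssim\|f\|_1$, the resulting $g$ has $\|g\|_1\lesssim\lambda^\varepsilon\|f\|_1$ and $\|g\|_\infty\lesssim1$.

Choose $\varphi\ge0$ with $\|\varphi\|_1\lesssim1$, with Fourier support in $|\xi|\le\lambda$, and with $\varphi\gtrsim\lambda^{nd}$ on $|x|\le\lambda^{-1}$. By (1.1),
$$0\le g\lesssim g*\varphi=\sum_{l=0}^k\Delta_l(g*\varphi).$$
Positivity of $A_t$ now gives $\|\mathcal Mg\|_p^p\lesssim\lambda^\varepsilon S_k^pR^d\|f\|_1$.

Put $\theta:=p/(2p-2)\in(0,1)$. By Hölder's inequality and (1.2),
$$\|\mathcal MP_kf\|_p^p\le\Big(\int\sup_{t\in\mathbb T}\frac{|A_tP_kf|^{2p-2}}{(A_tg)^{p-2}}\Big)^{\theta}\|\mathcal Mg\|_p^{p(1-\theta)}\lesssim\lambda^{\varepsilon-\sigma\theta}S_k^{p(1-\theta)}R^d\|f\|_1 .$$
Taking $\varepsilon<\sigma\theta$, we get $\mathfrak m_k\lesssim q^{-ck}S_k^{1-\theta}$ for some $c>0$. Summation gives $S_k\le C+CS_k^{1-\theta}$. So $S_k\lesssim1$, and therefore $\mathfrak m_k\lesssim q^{-ck}$.

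This is a restricted type estimate. Interpolating it with the trivial $L^\infty$ bound, we obtain for every $n<p<\infty$ some $c(p)>0$ with
$$\|\mathcal MP_kf\|_p\lesssim R^{d/p}q^{-c(p)k}\|f\|_p\qquad(k\ge1).\tag{2.2}$$

*All dilations.* We have
$$\sup_{t\neq0}|A_tf|\lesssim\mathcal Hf+\sum_{k\ge1}\Big(\sum_{l\in\mathbb Z}\sup_{t\in\mathbb T}|A_{\varpi^lt}P_{k+l}f|^p\Big)^{1/p}.$$
Let $\tilde P_l:=P_{\le l+2}-P_{\le l-3}$, so that $P_l=P_l\tilde P_l$. Interpolation between $L^2$ and $L^\infty$ gives $\sum_l\|\tilde P_lf\|_p^p\lesssim\|f\|_p^p$. Apply the rescaled form of (2.2) to $\tilde P_{k+l}f$, and sum first in $l$ and then in $k$. ∎

## 3. Symmetries and model curves

An invertible linear map applied to a curve does not change the $L^p$ norm of its maximal function. If $\gamma$ is non-degenerate at $s_0$, then for large $k$ the curve $s\mapsto\gamma(s_0+\varpi^ks)$ is a model curve for some $C_0$. Compactness and Proposition 2.1 thus give the sufficiency in Theorem 1.1.

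Now let $\gamma$ be as in Theorem 1.2 and let $s_0\in Q$. By Gaussian elimination there are linear coordinates in which
$$\gamma_i(s_0+s)=\gamma_i(s_0)+s^{a_i}(1+O(s)),\qquad1\le a_1<\dots<a_n.$$
Consider the curves $\gamma^l$ with components $\varpi^{-la_i}\gamma_i(s_0+\varpi^ls)$. As $l\to\infty$, the power series $\gamma^l-\gamma^l(0)$ converge on every disc to $(s^{a_1},\dots,s^{a_n})$. This monomial curve is non-degenerate for $s\ne0$, because
$$\det\Big(\binom{a_i}{j}\Big)_{i,j=1}^n=\frac{\prod_ia_i\prod_{i<i'}(a_{i'}-a_i)}{1!\,2!\cdots n!}\ne0 .$$
In particular, the degenerate points of $\gamma$ are isolated, and so $m:=m(\gamma)$ is finite. We check in §8 that $m\ge n$.

Cover $\mathbb T$ by finitely many small discs. On each of them, $\gamma^l$ reparametrises to a model curve, with $C_0$ independent of $l$ for large $l$. By the definition of $m$, we have $\gamma_i(s_0)=0$ whenever $a_i>m$. These model curves therefore have $R\lesssim q^{lm}$.

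By Proposition 2.1, the part of $M_\gamma$ with $s\in s_0+\varpi^l\mathbb T$ has norm $O(q^{-ld}q^{lmd/p})$. This is summable when $p>m$. A compactness argument gives the sufficiency in Theorem 1.2.

## 4. Key analytic ingredients

In §§4–7, $\gamma$, $f$ and $\lambda$ are as in Theorem 1.3. Let $K$ be a large power of $q$, to be chosen in terms of $\varepsilon$, and put $\eta:=K^{-n}$. Implied constants may depend on $K$ unless we say otherwise. We may assume that $\lambda$ is large (see §5.1).

### 4.1. Decomposition by Newton polygons

Put $\phi_j(\xi,s):=\xi\cdot\gamma^{[j]}(s)$. For $|s|\le1$, the map $\phi=(\phi_1,\dots,\phi_n)$ is a linear change of the variable $\xi$, and both it and its inverse are bounded.

Choose a partition of unity $1=\psi_0+\sum_{c\in\mathcal C}\psi_c$ on $\mathbb K$ with the following properties.

- The set $\mathcal C\subset\{|c|>1\}$ has $O(1)$ points in each annulus $B<|c|\le qB$.
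- The function $\psi_0$ is a bump at scale $1$ supported in $|z|\le2$.
- Each $\psi_c$ is a bump at scale $|c|$ supported in $|z-c|\le\eta|c|$.

Given $(c_1,\dots,c_n)\in(\{0\}\cup\mathcal C)^n$, let $1=B_0\le B_1\le\dots\le B_n$ be the least non-decreasing log-concave sequence with $B_j\ge|c_j|$. Put $r_j:=B_{j-1}/B_j$ and $r_{n+1}:=1$. Then
$$r_1\le r_2\le\dots\le r_{n+1}=1,\qquad r_1\cdots r_j=B_j^{-1}.$$
Call $j\in\{1,\dots,n\}$ a *vertex* if $r_j<r_{j+1}$. At a vertex, $B_j=|c_j|$.

Two tuples belong to the same *class* if they have the same sequence $(B_j)$ and the same entries at its vertices. Within a class, the other entries range independently over $|c_l|\le B_l$. The sum of $\prod_j\psi_{c_j}(z_j)$ over a class is therefore
$$a(z)=\prod_{j\text{ a vertex}}\psi_{c_j}(z_j)\prod_{l\text{ not a vertex}}\Big(1-\sum_{|c|>B_l}\psi_c(z_l)\Big).$$
This is a product of bumps at scales $B_1,\dots,B_n$. On its support,
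$$|z_l|\le2B_l\ \text{ for all }l,\qquad|z_j-c_j|\le\eta B_j\ \text{ at each vertex }j.\tag{4.1}$$

Only classes with $B_n\sim\lambda$ are relevant to $f$, and there are $O((\log\lambda)^n)$ of them. For such a class define
$$\widehat{f_s}(\xi):=a(\phi(\xi,s))\hat f(\xi),\qquad A^a_tf(x):=\int f_s(x-t\gamma(s))\chi(s)\,ds .$$
Then $A_tf=\sum_aA_t^af$.

For $w=\sum_jw_j\gamma^{[j]}(s)$, put $\|w\|_s:=\max_jB_j|w_j|$, so that $\|w\|_s\lesssim\lambda|w|$. Define
$$g_s(x):=\sup_w|f_s(x+w)|^2(1+\eta\|w\|_s)^{-L}.$$
By the triangle inequality,
$$|f_s|^2\le g_s,\qquad g_s(x+w)\le(1+\eta\|w\|_s)^Lg_s(x).\tag{4.2}$$

### 4.2. A reverse square function inequality

**Lemma 4.1** (cf. [3, 7, 9]). *Let $1\le i\le n$. Let $\mathcal U$ be a finite family of subsets of $\{|u|\le2\}$ of diameter at most $2/K$, such that each disc of radius $1/K$ meets at most $C_1$ of them. For $U\in\mathcal U$, let $H_U$ be a Schwartz function on $\mathbb K^i$ with Fourier support within $C_1K^{-i}$ of $\{(u,\dots,u^i):u\in U\}$. Then*
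$$\int\Big|\sum_UH_U\Big|^{2i}\le C\int\Big(\sum_U|H_U|^2\Big)^i,$$
*where $C$ depends only on $\mathbb K$, $n$ and $C_1$.*

### 4.3. A common majorant

**Proposition 4.2.** *For each class with $r_2<1$ there is a function $g^a$ satisfying (1.1) such that $g_s\lesssim g^a$ for all $|s|\le1$. Moreover,*
$$\int\|f_s\|_2^2\,\chi(s)\,ds\lesssim\lambda^\varepsilon r_2^d\|f\|_2^2.\tag{4.3}$$

## 5. Proof of Theorem 1.3

Let $g$ be the maximum of $|f|^2*\omega$ and all the functions $g^a$. After renaming $\varepsilon$, it satisfies (1.1). Since there are $O((\log\lambda)^n)$ classes and the range of $\sigma$ is open, it suffices to prove (1.2) with $A_t^af$ in the numerator.

### 5.1. The non-stationary classes

For $t\in\mathbb T$ we have $A_tg(x)\gtrsim|f|^2*\omega(x-tv_0)$. By (2.1), it is therefore enough to show that
$$|A^a_tf(x)|^2\lesssim\lambda^{-1}|f|^2*\omega(x-tv_0).\tag{5.1}$$
For bounded $\lambda$ this holds for $A_tf$ itself, because $f$ is band-limited. This justifies our assumption that $\lambda$ is large.

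Suppose that $r_2>\lambda^{-1/(4n)}$. Then $B_1=B_nr_2\cdots r_n\gtrsim\lambda^{3/4}$, so $r_1<r_2$ and $1$ is a vertex. The operator $A^a_t$ is a translation by $tv_0$ composed with the multiplier
$$\int e\big(-t\,\xi\cdot(\gamma(s)-v_0)\big)\,a(\phi(\xi,s))\,\chi(s)\,ds,$$
which is supported in $|\xi|\lesssim\lambda$. On the support of the integrand, the phase has first derivative $\gtrsim\lambda^{3/4}$ and higher Taylor coefficients $O(\lambda)$.

In the archimedean case, each $s$-derivative of the amplitude costs $O(\lambda^{1/4})$. Each integration by parts thus gains $\lambda^{-1/2}$. The multiplier and its $\xi$-derivatives are $O_M(\lambda^{-M})$ for every $M$, and (5.1) follows.

In the non-archimedean case, split the integral into discs of radius $\sim\lambda^{-2/3}$. On each disc the amplitude is constant. Where it is non-zero, the exponential is a constant multiple of a non-trivial character. So the multiplier vanishes.

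From now on we assume that $r_2\le\lambda^{-1/(4n)}$.

### 5.2. Subdividing the cells

Let $\rho$ be a Schwartz function on $\mathbb K$ with $|\rho|\ge1$ on the unit disc and with Fourier support in the unit disc. For $I\subset\mathbb K$ and $z=(x,t)$, put
$$F_I(z):=\rho(t)\int_If_s(x-t\gamma(s))\chi(s)\,ds,\qquad G_I(z):=\int_Ig_s(x-t\gamma(s))\chi(s)\,ds .$$
We drop the subscript when $I=\mathbb K$. Suppose that $J$ is a disjoint union of sets $I$. Hölder's inequality gives, for $i\geq1$,
$$\Big(\sum_I|F_I|^2\Big)^iG_J^{1-i}\le\sum_I|F_I|^{2i}G_I^{1-i}.\tag{5.2}$$

**Lemma 5.1.** *Let $1\le i\le j\le n$, and let $J$ be a cell of size $r$, where*
$$r_j/\eta\le r\le\eta r_{j+1}.\tag{5.3}$$
*Let $I$ run over the cells of size $r/K$ in $J$. Then*
$$\int_{\mathbb K^{n+1}}|F_J|^{2i}G_J^{1-i}\le C_*\sum_I\int_{\mathbb K^{n+1}}|F_I|^{2i}G_I^{1-i},$$
*with $C_*$ independent of $K$.*

*Proof.* All constants in this proof are independent of $K$. By (5.3), $j$ is a vertex and
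$$B_lr^l\le\eta B_jr^j\quad(0\le l\le n,\ l\ne j),\qquad B_nr^{n+1}\le\eta B_jr^j.\tag{5.4}$$
Put $\Gamma(s):=(\gamma(s),1)$. Choose $s_J\in J\cap\operatorname{supp}\chi$ and $\varrho\in\mathbb K$ with $|\varrho|=r$. Define
$$V_k:=\frac{\Gamma^{[j-k]}(s_J)}{\binom jk c_j\varrho^k}\quad(1\le k\le i),\qquad Vw:=\sum_{k=1}^iw_kV_k\quad(w\in\mathbb K^i).$$
The binomial coefficients are non-zero by the hypothesis on the characteristic.

Let $s\in J\cap\operatorname{supp}\chi$ and $u:=(s_J-s)/\varrho$, so that $|u|\le2$. By Taylor's formula,
$$\Gamma^{[j-k]}(s_J)=\sum_{l=j-k}^n\binom l{j-k}(\varrho u)^{l-j+k}\,\Gamma^{[l]}(s)+O(r^{n+1-j+k}).$$
The remainder has last coordinate zero, so it can be expanded in $\Gamma^{[1]}(s),\dots,\Gamma^{[n]}(s)$. Using (5.4), we obtain
$$V_k=c_j^{-1}u^k\,\Gamma^{[j]}(s)+\sum_{l=0}^nb_l\,\Gamma^{[l]}(s),\qquad B_l|b_l|\lesssim\eta.\tag{5.5}$$
This has two consequences.

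First, the linear map $(x,t)\mapsto x-t\gamma(s)$ annihilates $\Gamma^{[0]}(s)$ and sends $\Gamma^{[l]}(s)$ to $\gamma^{[l]}(s)$ for $l\ge1$. It therefore sends $V_k$ to a vector of $\|\cdot\|_s$-norm $O(1)$. By (4.2),
$$G_J(z+Vw)\lesssim(1+\eta|w|)^LG_J(z)\qquad\text{for all }z,w.\tag{5.6}$$

Second, let $\zeta$ be a space-time frequency of $\rho(t)f_s(x-t\gamma(s))$. Then $|\zeta\cdot\Gamma^{[0]}(s)|\le1$, and the numbers $\zeta\cdot\Gamma^{[l]}(s)$, $l\ge1$, satisfy (4.1). So (5.5) gives
$$\zeta\cdot V_k=u^k+O(\eta)\qquad(1\le k\le i).$$

Take a Schwartz function $\psi$ on $\mathbb K^i$ with Fourier support in the ball of radius $\eta$, with $|\psi|\gtrsim1$ on $|w|\le\eta^{-1}$, and with $|\psi(w)|\lesssim_M(1+\eta|w|)^{-M}$. For fixed $z$, the functions $H_I(w):=\psi(w)F_I(z+Vw)$ satisfy the hypotheses of Lemma 4.1, since $\eta\le K^{-i}$. Using (5.6), then Lemma 4.1, and then (5.6) and (5.2), we find
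$$\begin{aligned}\int_{|w|\le1/\eta}\big(|F_J|^{2i}G_J^{1-i}\big)(z+Vw)\,dw&\lesssim G_J(z)^{1-i}\int\Big|\sum_IH_I\Big|^{2i}\lesssim G_J(z)^{1-i}\int\Big(\sum_I|H_I|^2\Big)^i\\&\lesssim\int|\psi(w)|^{2i}(1+\eta|w|)^{Li}\sum_I\big(|F_I|^{2i}G_I^{1-i}\big)(z+Vw)\,dw.\end{aligned}$$
Integrate in $z$ and cancel the factor $\eta^{-di}$ from both sides. ∎

### 5.3. Lowering the exponent

For $0<r\le1$ define
$$\mathcal E_i(r):=\sum_I\int_{\mathbb K^{n+1}}|F_I|^{2i}G_I^{1-i},$$
where $I$ runs over the cells whose size is the least power of $K$ that is at least $r$.

Let $i\le j$. We pass from $\mathcal E_i(r_{j+1})$ to $\mathcal E_i(r_j)$ by successive subdivisions by the factor $K$. There are at most $1+\log B_n/\log K$ of them. All but $O(n)$ satisfy (5.3) and cost $C_*$ each. By Cauchy–Schwarz and (5.2), each of the others costs at most $K^{di}$. Choosing $K$ with $K^\varepsilon\ge C_*$, we get
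$$\mathcal E_i(r_{j+1})\lesssim\lambda^\varepsilon\mathcal E_i(r_j)\qquad(1\le i\le j\le n).\tag{5.7}$$

For a cell $I$ of size $\sim r$, Cauchy–Schwarz also gives
$$|F_I(x,t)|^2\lesssim r^d|\rho(t)|^2\int_I|f_s(x-t\gamma(s))|^2\chi(s)\,ds\lesssim r^dG_I(x,t).$$
Hence
$$\mathcal E_i(r)\lesssim r^d\mathcal E_{i-1}(r)\quad(i\ge2),\qquad\mathcal E_1(r)\lesssim r^d\int\|f_s\|_2^2\chi(s)\,ds.\tag{5.8}$$

Starting from $\mathcal E_i(1)$, use (5.7) to reach $\mathcal E_i(r_i)$. Then use (5.8) to reach $\mathcal E_{i-1}(r_i)$, use (5.7) to reach $\mathcal E_{i-1}(r_{i-1})$, and continue in this way. The gains multiply to $(r_1\cdots r_i)^d=B_i^{-d}$. Since $B_i\gtrsim\lambda r_2^{n-i}$, inequality (4.3) yields
$$\int_{\mathbb K^{n+1}}|F|^{2i}G^{1-i}\lesssim\mathcal E_i(1)\lesssim\lambda^{(n+1)\varepsilon-d}\,r_2^{d(i+1-n)}\|f\|_2^2\qquad(1\le i\le n).\tag{5.9}$$

### 5.4. Putting everything together

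Put $\Lambda:=R\lambda$. The function $F(x,\cdot)$ has Fourier support in a disc of radius $O(\Lambda)$, so
$$|F(x,t)|^{2i}\lesssim_M\Lambda^d\int|F(x,t')|^{2i}(1+\Lambda|t-t'|)^{-M}\,dt'.$$
By (4.2), $G(x,t')\lesssim(1+\Lambda|t-t'|)^LG(x,t)$. Taking $M\ge Ln$ and applying (5.9), we obtain
$$\int\sup_t|F|^{2i}G^{1-i}\,dx\lesssim\Lambda^d\int_{\mathbb K^{n+1}}|F|^{2i}G^{1-i}\lesssim R^d\lambda^{(n+1)\varepsilon}r_2^{d(i+1-n)}\|f\|_2^2 .$$
Hölder's inequality between $i=n-1$ and $i=n$ gives
$$\int\sup_t|F|^{2p-2}G^{2-p}\,dx\lesssim R^d\lambda^{(n+1)\varepsilon}r_2^{d(p-n)}\|f\|_2^2.$$
For $t\in\mathbb T$ we have $|A^a_tf|\le|F|$, and $G\lesssim A_tg$ by Proposition 4.2. As $r_2\le\lambda^{-1/(4n)}$ and $\varepsilon$ may be taken arbitrarily small, this proves (1.2). ∎

## 6. Proof of the reverse square function inequality

Expand $(\sum_UH_U)^i$ as the sum of the products $H_{U_1}\cdots H_{U_i}$. Suppose that the Fourier supports of the products belonging to $(U_1,\dots,U_i)$ and $(U_1',\dots,U_i')$ meet. Then there are $u_l\in U_l$ and $u_l'\in U_l'$ with
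$$\sum_{l=1}^iu_l^k=\sum_{l=1}^i(u_l')^k+O(K^{-i})\qquad(1\le k\le i).$$
By Newton's identities, the elementary symmetric functions are polynomials in the power sums with coefficients in $\mathbb Z[1/i!]$, and $i!\ne0$ in $\mathbb K$. So the coefficients of $\prod_l(X-u_l)$ and $\prod_l(X-u_l')$ differ by $O(K^{-i})$.

Setting $X=u_k'$ shows that each $u'_k$ lies within $O(1/K)$ of some $u_l$. Each tuple therefore interacts with $O(1)$ tuples, uniformly in $K$. By Plancherel's theorem,
$$\int\Big|\sum_UH_U\Big|^{2i}\le C\sum_{U_1,\dots,U_i}\int|H_{U_1}\cdots H_{U_i}|^2=C\int\Big(\sum_U|H_U|^2\Big)^i.$$
This proves Lemma 4.1. ∎

## 7. Proof of the majorant estimate

Cover the unit disc by cells $I$ of size $\sim\kappa r_2$, where $\kappa>0$ is a small constant. Choose $s_I\in I$ in the unit disc. For $1\le l\le k\le n$ we have $B_kr_2^{k-l}\le B_l$. So Taylor's formula gives, for $s\in I$ with $|s|\le1$,
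$$\|\gamma^{[l]}(s_I)-\gamma^{[l]}(s)\|_s\le C\kappa B_l\qquad(1\le l\le n).\tag{7.1}$$
For small $\kappa$, the norms $\|\cdot\|_s$ and $\|\cdot\|_{s_I}$ are therefore comparable.

Since $r_2<1$, there is a least vertex $j\ge2$, and $B_1=B_jr_2^{j-1}$. Choose a bump $\vartheta_1$ at scale $B_1$ equal to $1$ for $|z|\le3B_1$. Choose a bump $\vartheta_j$ at scale $B_j$ equal to $1$ for $B_j/3\le|z|\le3B_j$ and to $0$ for $|z|\le B_j/4$. Define
$$\widehat{f^I}(\xi):=\vartheta_1(\phi_1(\xi,s_I))\,\vartheta_j(\phi_j(\xi,s_I))\,\hat f(\xi).$$
This multiplier is the Fourier transform of a measure of mass $O(1)$, so $\|f^I\|_\infty\lesssim\|f\|_\infty$. By (4.1) and (7.1), it equals $1$ on the support of $a(\phi(\cdot,s))$ for $s\in I$.

Thus $f_s$ is the convolution of $f^I$ with the kernel of $a(\phi(\cdot,s))$. That kernel is bounded by a constant times
$$\omega_I(w):=(B_1\cdots B_n)^d(1+\|w\|_{s_I})^{-L},\qquad\text{where }\|\omega_I\|_1\sim1.$$
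By Cauchy–Schwarz,
$$|f_s(x+w)|^2\lesssim|f^I|^2*\omega_I(x+w)\lesssim(1+\|w\|_s)^L\,|f^I|^2*\omega_I(x).$$
Hence $g_s\lesssim g^a:=\max_I|f^I|^2*\omega_I$.

The last two properties in (1.1) are immediate for $g^a$. The first property and (4.3) both follow from
$$\sum_I\|f^I\|_2^2\lesssim(\log\lambda)^{d+1}\|f\|_2^2.\tag{7.2}$$

To prove (7.2), fix $\xi$ with $|\xi|\sim\lambda$. Let $P$ be the truncation of the power series $\phi_1(\xi,\cdot)$ at degree $D\sim\log\lambda$. We choose $D$ so that, on the unit disc,
$$P=\phi_1+O(\lambda^{-1}),\qquad P^{[j-1]}=j\phi_j+O(\lambda^{-1}).$$
If the multiplier defining $f^I$ is non-zero at $\xi$, then
$$|P(s_I)|\lesssim B_1=B_jr_2^{j-1},\qquad|P^{[j-1]}(s_I)|\gtrsim B_j.$$
Factor $P$ over an algebraic closure of $\mathbb K$, and let $\delta$ be the distance from $s_I$ to the nearest root. Then
$$\delta^{j-1}|P^{[j-1]}(s_I)|\le D^{j-1}|P(s_I)|,$$
so $\delta\lesssim Dr_2$. There are at most $D$ roots, so this happens for $O(D^{d+1})$ cells $I$. Plancherel's theorem gives (7.2), and Proposition 4.2 follows. ∎

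## 8. Necessary conditions

**The bound $m(\gamma)\ge n$.** In both Theorem 1.1 and Theorem 1.2, $\gamma$ is non-degenerate on some open subset of $Q$. Suppose that all its osculating hyperplanes there pass through the origin. Then $\gamma=\sum_{j=1}^{n-1}b_j\gamma^{[j]}$ with $b_j$ analytic. Differentiating gives
$$\gamma^{[1]}=\sum_{j=1}^{n-1}\big(b_j'\gamma^{[j]}+(j+1)b_j\gamma^{[j+1]}\big).$$
Comparing the coefficients of $\gamma^{[n]},\dots,\gamma^{[2]}$ in turn gives $b_{n-1}=\dots=b_1=0$. So $\gamma=0$, which is absurd. Hence $m(\gamma)\ge n$.

The necessity in both theorems now follows from the next result, a variant of Stein's classical example.

**Proposition 8.1.** *Suppose $\xi\cdot\gamma(s)-c$ vanishes to order $m\ge2$ at $s_0\in Q$, where $c\ne0$. Then $M_\gamma$ is unbounded on $L^p$ for $1\le p\le m$.*

*Proof.* For a large constant $C$, put
$$f(x):=\frac{|\xi\cdot x|^{-d/m}}{\log(2+|\xi\cdot x|^{-1})}\,\mathbf 1_{\{|x|\le C\}}.$$
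Then $f\in L^p$ for $p\le m$. Given $|x|\le1$ with $\xi\cdot x\ne0$, take $t=\xi\cdot x/c$. Near $s_0$ we have $|\xi\cdot(x-t\gamma(s))|\sim|t||s-s_0|^m$. The integral defining $M_\gamma f(x)$ therefore diverges. ∎

Finally, the restriction on the characteristic is sharp.

**Proposition 8.2.** *Let $\mathbb K=\mathbb F_q((T))$ have characteristic $\ell\le n$. Then some non-degenerate curve has $M_\gamma$ unbounded on $L^p$ for every $p<\infty$.*

*Proof.* Let $Q=\mathbb F_q[[T]]$. Put $\gamma_j(s)=s^j$ for $j\ne\ell$ and $\gamma_\ell(s)=T+s^\ell$. The matrix of Taylor coefficients is unitriangular, so $\gamma$ is non-degenerate. Put $S:=\mathbb F_q[[T^\ell]]$ and
$$E_k:=\{x\in Q^n:x_\ell\in S+T^{k\ell}Q\},\qquad E'_k:=\{x\in Q^n:x_\ell\in S+TS+T^{k\ell}Q\}.$$
For $x\in E_k'$ there is a non-zero $t\in S$ with $x_\ell-Tt\in S+T^{k\ell}Q$. Since $s^\ell\in S$, we have $x-t\gamma(s)\in E_k$ for all $s\in Q$. Thus $M_\gamma\mathbf 1_{E_k}\ge1$ on $E_k'$, while $|E_k'|=q^k|E_k|$. ∎
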